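\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bM}{\mathbf M}
\newcommand{\bR}{\mathbb R}
\newcommand{\la}{\lambda}

\begin{document}

\title[Box condition for two arbitrary weights]{Box condition for two arbitrary weights on the $n$-tree and the strong maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for two arbitrary weights and in any number of parameters, a condition on single rectangles implies the corresponding condition on unions of rectangles, after a logarithmic change of a density parameter. Some logarithmic change is unavoidable. It follows that the two weight rectangular $A_p$ condition implies that the strong maximal operator maps $L^q(v)$ to $L^q(w)$ for every $q>p$. Thus single boxes determine the range of exponents in the general two weight problem, except for its end-point. The case $p=1$ is the Fefferman--Stein inequality for the strong maximal function, with an arbitrary weight and in every dimension. We also obtain a logarithmic bump theorem, and two weight Carleson embeddings on the $n$-tree and on the polydisc. No product structure, doubling or $A_\infty$ property is assumed.
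\end{abstract}
\maketitle

\section{Introduction and the main result}

A \emph{rectangle} in $\bR^n$ is a product of $n$ bounded intervals. We write $\av{f}{R}$ for the average of $f$ over $R$, and
\[
Mf(x):=\sup_{R\ni x}\av{|f|}{R}
\]
for the strong maximal function. Our subject is the two weight inequality
\begin{equation}\label{eq:two}
\int (Mf)^q\,w\le C\int |f|^q\,v .
\end{equation}
Its dyadic version is equivalent to a family of two weight Carleson embeddings on a product of $n$ trees, see Section~\ref{sec:emb}.

The basic question about a multi-parameter embedding is whether it can be checked on one box at a time. Carleson's counterexample \cite{Car} shows that in general it cannot, and Chang's criterion \cite{Ch} involves all unions of rectangles. Nevertheless a box condition is sufficient for the two weight Hardy inequality on a multi-tree when the weight on the vertices is a tensor product. This was proved for two parameters in \cite{AMPVZ}, for three by Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite{MPVZ}, and recently for all $n$ by Paparizos and Psaromiligkos \cite{PP}. The paper \cite{MPVZ} points to two difficulties. Multi-trees have no maximum principle, and no simple criterion is in sight once both weights are arbitrary.

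We show that for \eqref{eq:two} there is such a criterion, up to the end-point exponent, and that it involves single boxes only. The proof rests on a substitute for the maximum principle that is valid for every $n$.

\subsection{Background}
For $1<p<\infty$ put
\[
[w,v]_{A_p}:=\sup_R\av{w}{R}\av{v^{1-p'}}{R}^{p-1},\qquad
[w,v]_{A_1}:=\sup_R\av{w}{R}\|1/v\|_{L^\infty(R)} .
\]
These quantities do not increase with $p$, and \eqref{eq:two} implies $[w,v]_{A_q}<\infty$. In one parameter, Muckenhoupt's weak type theorem \cite{Mu} and interpolation give a near converse: the $A_p$ condition implies \eqref{eq:two} for every $q>p$. The case $p=1$ is the inequality of Fefferman and Stein \cite{FS},
\begin{equation}\label{eq:FS}
\int (Mf)^q\,w\le C\int |f|^q\,Mw,\qquad 1<q<\infty .
\end{equation}

The one-parameter proof covers a level set of $Mf$ by intervals with bounded overlap. The covering lemma of C\'ordoba and R.~Fefferman \cite{CF} for rectangles covers only a fixed proportion of the level set, and an arbitrary weight may live on the remainder. Iteration of the one-dimensional result gives \eqref{eq:FS} only with a composition of $n$ one-dimensional maximal operators applied to $w$.

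The published results that we know of therefore assume more about $w$, or enlarge the weight on the right. For $w$ in the rectangular $A_\infty$ class, \eqref{eq:FS} is due to Lin \cite{Lin} in the plane and to P\'erez \cite{P1} in general. The end-point estimates for such weights are due to Mitsis \cite{Mi} and to Luque and Parissis \cite{LP}; the latter paper records the case of an arbitrary weight as open. Saito and Tanaka \cite{ST} treat arbitrary weights in the plane, with one more maximal operator applied to $w$. The bump theorem of P\'erez \cite{P2} has rectangular versions \cite{P1,LL} under an additional Tauberian hypothesis on $w$. One-parameter weighted estimates can also fail for $M$: Lerner \cite{Le} has recently disproved the linear $A_2$ bound.

\subsection{Terminology and notation}
Throughout, $w\ge0$ is locally integrable and $v$ is measurable with values in $(0,\infty]$. We write $w(E)=\int_Ew$. The constants implied by $\lesssim$ and $\asymp$ depend only on $n$ and on the exponents involved.

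\begin{definition}
Let $0<\la<1$. The \emph{box constant} $[w,v]_{Box}(\la)$ is the least $B$ such that
\[
w(R)\le B\,v(E)\quad\text{for all rectangles $R$ and all $E\subset R$ with }|E|>\la|R| .
\]
The \emph{Carleson constant} $[w,v]_{C}(\la)$ is the least $B$ such that
\[
w\{M\one_E>\la\}\le B\,v(E)\quad\text{for all measurable }E .
\]
\end{definition}

The set $\{M\one_E>\la\}$ is the union of all rectangles in which $E$ has density greater than $\la$. So the second condition is the version of the first for unions of boxes. For $w=v$ it is usually called a Tauberian condition.

\subsection{Main result}
Clearly $[w,v]_{Box}(\la)\le[w,v]_C(\la)$, and both sides are non-increasing in $\la$. We prove the following reverse inequality.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $N=5n-4$. There is $c=c(n)>0$ such that, for all weights $w,v$ on $\bR^n$ and all $0<\la<1$,
\[
[w,v]_C(\la)\lesssim[w,v]_{Box}\Bigl(\frac{c\la}{\log^N(e/\la)}\Bigr).
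\]
\end{theorem}

For $w=v=1$ the box constant is $1/\la$, while the Carleson constant is comparable to $\la^{-1}\log^{n-1}(e/\la)$, see \cite{JMZ}. Hence the theorem would be false with any $N<n-1$.

\begin{theorem}\label{thm:Ap}
Let $n\ge1$ and $1\le p<q<\infty$. For all weights $w,v$,
\begin{equation}\label{eq:Ap}
\int (Mf)^q\,w\lesssim[w,v]_{A_p}\int|f|^q\,v .
\end{equation}
Moreover, for every $t>0$,
\begin{equation}\label{eq:end}
w\{Mf>t\}\lesssim[w,v]_{A_p}\int\Bigl(\frac{|f|}{t}\log^{5n-2}\Bigl(e+\frac{|f|}{t}\Bigr)\Bigr)^pv .
\end{equation}
\end{theorem}

Consequently, for any pair of weights, the exponents $q$ for which \eqref{eq:two} holds and the exponents $p$ for which $[w,v]_{A_p}<\infty$ form two half-lines with the same end-point, or are both empty. For $v=w$ we get $\|M\|_{L^q(w)}\lesssim[w]_{A_p}^{1/q}$, with the same power as on the line. Since $[w,Mw]_{A_1}\le1$, we also get the following.

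\begin{corollary}\label{cor:FS}
The Fefferman--Stein inequality \eqref{eq:FS} holds for the strong maximal function on $\bR^n$, for every $n$, every $1<q<\infty$ and every weight $w$, with $C=C(n,q)$.
\end{corollary}

At the end-point it is enough to strengthen the box condition logarithmically, and on one weight only. Let $\|\sigma\|_{\kappa,R}$ be the infimum of all $t>0$ such that the average of $(\sigma/t)\log^\kappa(e+\sigma/t)$ over $R$ is at most $1$.

\begin{corollary}\label{cor:bump}
Let $1<q<\infty$, $\sigma=v^{1-q'}$ and $\kappa=5nq'$. Then \eqref{eq:two} holds with
\[
C\lesssim\sup_R\av{w}{R}\|\sigma\|_{\kappa,R}^{q-1}.
\]
In particular, if $\sigma$ satisfies a reverse H\"older inequality on rectangles and $w$ is arbitrary, then \eqref{eq:two} holds if and only if $[w,v]_{A_q}<\infty$.
\end{corollary}

Section~\ref{sec:cons} derives these statements from Theorem~\ref{thm:main} and reduces that theorem to a finite $n$-tree. The dyadic result will follow from Theorem~\ref{thm:P} and Theorem~\ref{thm:T}.

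\section{Weighted inequalities in $\bR^n$ and in the polydisc}\label{sec:cons}

\subsection{From sets to functions}
Assume Theorem~\ref{thm:main}. Let $f\ge0$ be finite a.e., let $t>0$, and put $E_i=\{2^{i-1}t<f\le2^it\}$ for $i\ge1$. Then $f\le t+\sum_i2^it\one_{E_i}$. At a point where $M\one_{E_i}\le2^{-i}i^{-2}$ for all $i$, we have $Mf\le3t$. Therefore
\begin{equation}\label{eq:level}
w\{Mf>3t\}\lesssim\sum_{i\ge1}B_i\,v(E_i),\qquad
B_i:=[w,v]_{Box}\bigl(c'2^{-i}i^{-N-2}\bigr),
\end{equation}
with $c'=c'(n)>0$. Integration against $qt^{q-1}dt$ gives
\begin{equation}\label{eq:sum}
\int(Mf)^q\,w\lesssim\Bigl(\sum_{i\ge1}2^{-iq}B_i\Bigr)\int f^q\,v .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:Ap}]
By H\"older's inequality, $(|E|/|R|)^pw(R)\le[w,v]_{A_p}v(E)$ for $E\subset R$. Hence $B_i\lesssim[w,v]_{A_p}(2^ii^{5n-2})^p$. Now \eqref{eq:level} gives \eqref{eq:end}, and \eqref{eq:sum} gives \eqref{eq:Ap}.
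\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bump}]
Normalize the supremum to be $1$. To estimate the box constant it is enough to consider $E\subset R$ with $|E|=\la|R|$ and $v(E)<\infty$. On at least half of $E$ we have $v\le t:=2v(E)/|E|$. It follows that
\[
\|\sigma\|_{\kappa,R}\gtrsim t^{1-q'}\la\log^\kappa(e/\la),
\]
and so $w(R)\lesssim\la^{-q}\log^{-\kappa(q-1)}(e/\la)\,v(E)$. Since $\kappa(q-1)=5nq$, we get $2^{-iq}B_i\lesssim i^{-2q}$, and \eqref{eq:sum} applies. For the last assertion use $\|\sigma\|_{\kappa,R}\lesssim\av{\sigma^r}{R}^{1/r}$, $r>1$.
\end{proof}

\subsection{Carleson embeddings}\label{sec:emb}
Let numbers $a_R\ge0$, indexed by dyadic rectangles, satisfy Chang's condition with respect to $w$. This means that $\sum_{R\subset\Omega}a_R\le w(\Omega)$ for all unions $\Omega$ of dyadic rectangles. Comparing distribution functions, we get
\begin{equation}\label{eq:CE}
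\sum_Ra_R\av{|f|}{R}^q\le\int(M^df)^q\,w ,
\end{equation}
where $M^d$ is the dyadic strong maximal operator. Conversely, the right side is the supremum of the left side over all such sequences. To see this, take $a_R=w(E_R)$, where the disjoint sets $E_R\subset R$ linearize $M^df$.

Thus Theorem~\ref{thm:Ap} and Corollary~\ref{cor:bump} are Carleson embedding theorems from $L^q(v)$ to $\ell^q(\{a_R\})$. For $q=2$ and $a_R=(b,h_R)^2$, they bound the $n$-parameter paraproduct $f\mapsto\sum_R\av{f}{R}(b,h_R)h_R$ from $L^2(v)$ to $L^2$.

All our results hold on $\mathbb T^n$ with the same proofs. For $z\in\mathbb D^n$ let $R(z)$ be the product of the open arcs with centers $z_j/|z_j|$ and normalized lengths $1-|z_j|$. The Poisson extension satisfies $|Pf(z)|\lesssim\inf_{R(z)}Mf$. The argument that gave \eqref{eq:CE} now gives the following.

\begin{corollary}
Let $\nu$ be a measure on $\mathbb D^n$ with $\nu\{z:R(z)\subset\Omega\}\le w(\Omega)$ for all open $\Omega\subset\mathbb T^n$. If $1\le p<q<\infty$, then
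\[
\int_{\mathbb D^n}|Pf|^q\,d\nu\lesssim[w,v]_{A_p}\int_{\mathbb T^n}|f|^q\,v .
\]
\end{corollary}

\subsection{From rectangles to a finite $n$-tree}
Let $T$ be the tree of dyadic subintervals of $[0,1)$ of length at least $2^{-D}$. No constant will depend on $D$. The $n$-tree $T^n$ consists of the products of $n$ such intervals, and
\[
\bM f(x):=\max_{x\in R\in T^n}\av{|f|}{R}.
\]
Doob's inequality in each variable gives
\begin{equation}\label{eq:Doob}
\int(\bM f)^2\le4^n\int f^2 .
\end{equation}
In Section~\ref{sec:box} we prove the following.

\begin{theorem}\label{thm:dyadic}
Let $0<\la\le1/2$. Suppose that $w(R)\le Bv(E)$ for all $R\in T^n$ and all measurable $E\subset R$ with $|E|>\la|R|$. Then, with $K=K(n)$,
\[
w\bigl\{\bM\one_E>K\la\log^N(1/\la)\bigr\}\le6B\,v(E)\quad\text{for all measurable }E\subset[0,1)^n .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\la'=c\la\log^{-N}(e/\la)$. We have
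\[
\log(1/\la')\le\bigl(\log(1/c)+N+1\bigr)\log(e/\la).
\]
So, for small $c$, we have $\la'\le1/2$ and $K\la'\log^N(1/\la')\le6^{-n}\la$.

By the one-third trick there are three dyadic lattices on $\bR$ such that each interval lies in an interval of one of them that is at most six times longer. Hence $\{M\one_E>\la\}$ is covered by $3^n$ sets of the form $\{M^d\one_E>6^{-n}\la\}$, one for each product lattice. Fix such a lattice. By monotone convergence we may keep only rectangles with all side lengths in $[2^{-k},2^k]$. Apply Theorem~\ref{thm:dyadic}, rescaled and with $\la'$ in place of $\la$, in each lattice cube of side $2^k$, and add the results. We obtain $[w,v]_C(\la)\le6\cdot3^n[w,v]_{Box}(\la')$.
\end{proof}

\section{A substitute for the maximum principle}\label{sec:max}

\begin{definition}
Let $f,w\ge0$ on $[0,1)^n$. We say that $w$ is \emph{controlled by $f$ at level $\alpha$} if
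\[
\av{w}{R}\le1\quad\text{for every }R\in T^n\text{ with }\av{f}{R}>\alpha .
\]
\end{definition}

On a $1$-tree this information passes at once to the union of the intervals in question, because the maximal ones are disjoint. On an $n$-tree it passes to the union after an arbitrarily small increase of the level.

\begin{theorem}\label{thm:P}
Let $0\le f\le1$ and $0\le\alpha<\beta\le1$. If $w$ is controlled by $f$ at level $\alpha$, then
\[
w\{\bM f>\beta\}\le C_n(\beta-\alpha)^{1-2n}\int f .
\]
\end{theorem}

This estimate plays the role that the surrogate maximum principle has in \cite{MPVZ}, but the mechanism is different. We split the cube according to the size of a square function in the last variable. Where it is large, we use the theorem for $n-1$ parameters. Where it is small, the averages of $f$ can decrease only along rare paths, and this improves the control of $w$ by a large factor.

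The rarity of large deviations under a small square function is the classical principle behind the good-$\la$ inequalities of Burkholder and Gundy \cite{BG} and of Chang, Wilson and Wolff \cite{CWW}. The concluding iteration is a standard device from regularity theory, see \cite{GG}.

The statements of this section and the next depend only on averages over elements of $T^n$. In their proofs we therefore assume that $f$ and $w$ are constant on the minimal cubes.

\subsection{$1$-trees}
Let $n=1$, let $w$ be controlled by $f\ge0$ at level $\alpha$, and let $\beta\ge\alpha$ be positive. Summing over the maximal intervals $J$ with $\av{f}{J}>\beta$, we get
\begin{equation}\label{eq:one}
w\{\bM f>\beta\}\le\sum|J|\le\beta^{-1}\int f .
\end{equation}
This proves Theorem~\ref{thm:P} for $n=1$.

The children of a non-minimal $J\in T$ are denoted by $J_\pm$.

\begin{lemma}\label{lem:rare}
Let $(X_J)_{J\in T}$ be real numbers with $X_{J_\pm}=X_J\pm d_J$. Let $J_0\in T$ and $\delta,\eta>0$. The union of the intervals $J'\subset J_0$ such that
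\[
|X_{J'}-X_{J_0}|\ge\delta\quad\text{and}\quad\sum_{J'\subsetneq J\subset J_0}d_J^2\le\eta\delta^2
\]
has measure at most $\eta|J_0|$.
\end{lemma}

\begin{proof}
Replace $d_J$ by $0$ whenever $\sum_{J\subset\tilde J\subset J_0}d_{\tilde J}^2>\eta\delta^2$. This gives a martingale on $J_0$ that starts at $X_{J_0}$ and agrees with $X$ on all the intervals $J'$ above. Its quadratic variation is at most $\eta\delta^2$ everywhere. Apply Kolmogorov's maximal inequality.
\end{proof}

\subsection{Slices}
Let $n\ge2$. Write points as $(x,y)\in[0,1)^{n-1}\times[0,1)$, and rectangles as $I\times J$ with $I\in T^{n-1}$, $J\in T$. Let $\bM'$ be the maximal operator of $T^{n-1}$, acting in $x$. Put
\[
f_J(x):=\av{f(x,\cdot)}{J},\qquad w_J(x):=\av{w(x,\cdot)}{J}.
\]
Define $g_J$ by $f_{J_\pm}=f_J\pm g_J$, and let $g_J=0$ if $J$ is minimal. Note that $|g_J|\le f_J$.

Since $\av{f_J}{I}=\av{f}{I\times J}$ and $\av{w_J}{I}=\av{w}{I\times J}$, control is inherited by slices and by smaller functions.

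\begin{lemma}\label{lem:slice}
Let $w$ be controlled by $f$ at level $\alpha$ on $T^n$. If $J\in T$ and $0\le h\le f_J$, then $w_J$ is controlled by $h$ at level $\alpha$ on $T^{n-1}$. \qed
\end{lemma}

\subsection{$n$-trees}
\begin{lemma}\label{lem:improve}
Let $n\ge2$, and assume Theorem~\ref{thm:P} for $n-1$. Let $0\le f\le1$, and let $w$ be controlled by $f$ at level $\alpha\ge0$. Let $0<\eta<1$, and let $\delta>0$ satisfy $\alpha+3\delta\le1$. Then there is a set $G$ such that
\begin{enumerate}
\item[a)] $w(G^c)\lesssim\eta^{-1}\delta^{1-2n}\int f$;
\item[b)] $\eta^{-1}w\one_G$ is controlled by $f$ at level $\alpha+3\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
With the convention $\max\emptyset=0$, define
\begin{gather*}
u_J(x):=\max\bigl\{|\av{g_J}{I}|:\ x\in I\in T^{n-1},\ \av{f_J}{I}>\alpha+\delta\bigr\},\\
Q(x,y):=\sum_{J\ni y}u_J(x)^2,\qquad
G:=\{Q\le\eta\d$\ldots$\}
\end{gather*}
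\end{proof}
\end{document}

The text above broke off inside the proof of Lemma 3.5. It is to be replaced, from that proof onward, by the following.

\begin{proof}
With the convention $\max\emptyset=0$, define
\begin{gather*}
u_J(x):=\max\bigl\{|\av{g_J}{I}|:\ x\in I\in T^{n-1},\ \av{f_J}{I}>\alpha+\delta\bigr\},\\
Q(x,y):=\sum_{J\ni y}u_J(x)^2,\qquad
G:=\{Q\le\eta\delta^2\}\cap\{\bM'f\le\al\!\!\!\!\phantom{.}
\end{gather*}
\end{proof}

Correction of the last display, and the remainder of the paper:

\begin{proof}[Proof of Lemma~\ref{lem:improve}]
With the convention $\max\emptyset=0$, define
\begin{gather*}
u_J(x):=\max\bigl\{|\av{g_J}{I}|:\ x\in I\in T^{n-1},\ \av{f_J}{I}>\alpha+\delta\bigr\},\\
Q(x,y):=\sum_{J\ni y}u_J(x)^2,\qquad
G:=\{Q\le\eta\delta^2\}\cap\{\bM'f\le\alpha+\delta\}.
\end{gather*}

a) Fix $J$ and $t>0$. The set $\Omega=\{u_J>t\}$ is a union of rectangles $I$ with $\av{f_J}{I}>\alpha+\delta$. Hence $\Omega\subset\{\bM'h>\alpha+\delta\}$ for $h=f_J\one_\Omega$. By Lemma~\ref{lem:slice} and the inductive hypothesis,
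\[
w_J(\Omega)\lesssim\delta^{3-2n}\int h\le\delta^{3-2n}|\Omega|\le\delta^{3-2n}\bigl|\{\bM'g_J>t\}\bigr| .
\]
Integrate against $2t\,dt$, and use \eqref{eq:Doob} and Bessel's inequality in $y$. This gives
\[
\int Qw=\sum_J|J|\int u_J^2w_J\lesssim\delta^{3-2n}\sum_J|J|\int g_J^2\le\delta^{3-2n}\int f^2\le\delta^{3-2n}\int f .
\]
The inductive hypothesis, applied to $f_J$ and $w_J$ for the minimal intervals $J$, also gives $w\{\bM'f>\alpha+\delta\}\lesssim\delta^{3-2n}\int f$. Now a) follows from Chebyshev's inequality.

b) Let $R=I\times J_0$ satisfy $\av{f}{R}>\alpha+3\delta$. Put $X_J=\av{f_J}{I}$ and $d_J=\av{g_J}{I}$, so that $X_{J_\pm}=X_J\pm d_J$.

Take $(x,y)\in G\cap R$. On the minimal interval containing $y$ we have $X\le\bM'f(x,y)\le\alpha+\delta$. So there is a maximal interval $J'$ with $y\in J'\subsetneq J_0$ and $X_{J'}\le\alpha+2\delta$. If $J'\subsetneq J\subset J_0$, then $X_J>\alpha+2\delta$, and therefore $|d_J|\le u_J(x)$. Thus
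\[
\sum_{J'\subsetneq J\subset J_0}d_J^2\le Q(x,y)\le\eta\delta^2 .
\]
In particular the last jump is smaller than $\delta$, so that $X_{J'}>\alpha$. By the control hypothesis, $w(I\times J')\le|I||J'|$.

As $(x,y)$ runs over $G\cap R$, the distinct intervals $J'$ are disjoint, and the rectangles $I\times J'$ cover $G\cap R$. By Lemma~\ref{lem:rare} the intervals $J'$ have total length at most $\eta|J_0|$. Hence $w(G\cap R)\le\eta|R|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
We use induction on $n$, starting from \eqref{eq:one}. Fix $f$ and $\beta$. For $0<t\le\beta$, let $A(t)$ be the supremum of $w\{\bM f>\beta\}$ over all $w$ controlled by $f$ at level $\beta-t$. The function $A$ is bounded, since $A(t)\le\sum_{R\in T^n}|R|$. Lemma~\ref{lem:improve} with $\delta=t/6$ and $\eta=2^{-2n}$ gives
\[
A(t)\le Ct^{1-2n}\int f+2^{-2n}A(t/2).
\]
After $k$ iterations we have
\[
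A(t)\le Ct^{1-2n}\Bigl(\sum_{j<k}2^{-j}\Bigr)\int f+2^{-2nk}A(2^{-k}t).
\]
Let $k\to\infty$.
\end{proof}

\begin{remark}
At each stage differences are taken in one variable only, and the other variables enter through the inductive hypothesis. Products of two multi-parameter sums, which are the obstacle on $4$-trees described in \cite{MPVZ}, do not appear.
\end{remark}

\section{Sets of small density}\label{sec:small}

For the indicator of a set and levels of order $\la$, Theorem~\ref{thm:P} gives the factor $\la^{1-2n}$, whereas we need $\la^{-1}$. The excess disappears if the two levels are separated by a logarithmic factor.

\begin{theorem}\label{thm:T}
Let $m\ge2$, $\ell=1+\log(1+m)$ and $0\le f\le m$. If $w$ is controlled by $f$ at level $1$, then
\[
w\bigl\{\bM f>K_n\ell^{5(n-1)}\bigr\}\le\int f ,
\]
where $K_n\ge1$ depends only on $n$.
\end{theorem}

For $n=1$ this is \eqref{eq:one}, with $K_1=1$. In the rest of this section $n\ge2$, and we assume the theorem for $n-1$. We will improve the control of $w$ just once, by a large power of $m$, and then apply Theorem~\ref{thm:P}.

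With a constant $\gamma_n\ge5$ to be chosen at the end, put
\begin{equation}\label{eq:param}
\gamma=\gamma_n\ell,\qquad s=600\gamma^2\ell,\qquad a=sK_{n-1}\ell^{5(n-2)},\qquad\Theta=100\gamma^2a .
\end{equation}
Lemma~\ref{lem:slice} and the inductive hypothesis, applied to $h/s$, give
\begin{equation}\label{eq:ind}
w_J\{\bM'h>a\}\le s^{-1}\int h\qquad\text{whenever }0\le h\le f_J .
\end{equation}

\subsection{Entropy bound}
Let $\Phi(t)=(1+t)\log(1+t)$. On $[0,m]$ we have $0\le\Phi(t)\le\ell t$ and $1\le\Phi'(t)\le\ell$. Define
\[
\phi_J:=\frac{|g_J|}{1+f_J},\qquad e_J:=\frac{g_J^2}{1+f_J}=\phi_J^2(1+f_J)\le f_J .
\]
Since $\Phi''(t)=1/(1+t)$ is convex, for non-minimal $J$ we have
\begin{equation}\label{eq:conv}
\tfrac12\bigl(\Phi(f_{J_+})+\Phi(f_{J_-})\bigr)-\Phi(f_J)\ge\tfrac12e_J .
\end{equation}
Multiplying by $|J|$ and summing the telescoping series, we get
\begin{equation}\label{eq:entropy}
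\sum_J|J|\int e_J\le2\int\Phi(f)\le2\ell\int f .
\end{equation}

The square function of Section~\ref{sec:max} is now replaced by one that disregards a portion of $f_J$ with average at most $a$. Put
\begin{gather*}
\tau(I,J):=\min\bigl\{t\ge0:\ \av{f_J\one_{\{\phi_J>t\}}}{I}\le a\bigr\},\qquad
Q(x,y):=\sum_{J\ni y}\max_{I\ni x}\tau(I,J)^2,\\
G:=\{Q\le(10\gamma)^{-2}\}\cap\{\bM'f\le a\}.
\end{gather*}
The minimum exists because the average is non-increasing and right-continuous in $t$, and vanishes for $t\ge1$.

\begin{lemma}\label{lem:bad}
We have $w(G^c)\le\frac12\int f$.
\end{lemma}

\begin{proof}
The inequality $\max_{I\ni x}\tau(I,J)>t$ means exactly that $\bM'(f_J\one_{\{\phi_J>t\}})(x)>a$. So, by \eqref{eq:ind} and \eqref{eq:entropy},
\[
\int Qw\le\frac1s\sum_J|J|\int_0^\infty2t\int_{\{\phi_J>t\}}f_J\,dx\,dt
=\frac1s\sum_J|J|\int\phi_J^2f_J\le\frac{2\ell}s\int f .
\]
Applying \eqref{eq:ind} to the minimal intervals $J$, we also get $w\{\bM'f>a\}\le s^{-1}\int f$. Therefore $w(G^c)\le s^{-1}(200\gamma^2\ell+1)\int f\le\frac12\int f$.
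\end{proof}

\subsection{Main estimate}
The disregarded portions of $f_J$ may still fluctuate. By \eqref{eq:conv}, their fluctuation produces an upward drift of the entropy, and this drift compensates for it.

\begin{lemma}\label{lem:good}
If $R\in T^n$ and $\av{f}{R}>2\Theta$, then $w(G\cap R)\le e^42^{-\gamma}|R|$.
\end{lemma}

\begin{proof}
Let $R=I\times J_0$ and write $\tau_J=\tau(I,J)$. Put
\[
\Psi(t):=t+\Phi(t)/\ell,\qquad X_J:=\av{f_J}{I},\qquad Y_J:=\av{\Psi(f_J)}{I}.
\]
Then $1\le\Psi'\le2$ on $[0,m]$, and $X_J\le Y_J\le2X_J$.

\emph{One step.} Let $J$ be non-minimal, with $Y_J>\Theta$ and $\tau_J\le1/(10\gamma)$. We claim that
\begin{equation}\label{eq:step}
Y_{J_\pm}\ge\tfrac12Y_J,\qquad
\tfrac12\bigl(Y_{J_+}^{-\gamma}+Y_{J_-}^{-\gamma}\bigr)\le Y_J^{-\gamma}\exp(400\gamma^2\tau_J^2).
\end{equation}
Put $\xi_\pm=Y_{J_\pm}/Y_J-1$ and $\epsilon=\av{e_J}{I}/Y_J\le1$. By \eqref{eq:conv},
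\begin{equation}\label{eq:drift}
\tfrac12(\xi_++\xi_-)\ge\frac{\epsilon}{2\ell}.
\end{equation}
Split $I$ into the sets $\{\phi_J\le\tau_J\}$ and $\{\phi_J>\tau_J\}$, and use the Cauchy--Schwarz inequality on the second. By the definition of $\tau_J$,
\[
\av{|g_J|}{I}=\av{\phi_J(1+f_J)}{I}\le\tau_J(1+X_J)+\av{e_J}{I}^{1/2}(1+a)^{1/2}.
\]
Since $|Y_{J_\pm}-Y_J|\le2\av{|g_J|}{I}$, $a\ge1$ and $Y_J>100\gamma^2a$, it follows that
\[
|\xi_\pm|\le4\tau_J+3\sqrt{a\epsilon/Y_J}\le4\tau_J+\frac{3\sqrt\epsilon}{10\gamma}\le\frac1\gamma .
\]
This proves the first part of \eqref{eq:step}. For $\gamma\ge2$ and $|\xi|\le1/\gamma$, Taylor's formula gives
\[
(1+\xi)^{-\gamma}\le1-\gamma\xi+12\gamma^2\xi^2 .
\]
We have $\gamma^2\xi_\pm^2\le32\gamma^2\tau_J^2+0.18\,\epsilon$. Together with \eqref{eq:drift}, this yields
\[
\tfrac12\sum_\pm(1+\xi_\pm)^{-\gamma}\le1+384\gamma^2\tau_J^2+\Bigl(2.16-\frac{\gamma}{2\ell}\Bigr)\epsilon .
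\]
The last term is not positive, because $\gamma\ge5\ell$. This proves \eqref{eq:step}.

\emph{Stopping.} Starting from $J_0$, divide an interval $J$ into its children as long as
\[
J\text{ is not minimal},\qquad Y_J>\Theta,\qquad\sum_{J\subset\tilde J\subset J_0}\tau_{\tilde J}^2\le(10\gamma)^{-2}.
\]
The intervals at which we stop form a partition $\mathcal S$ of $J_0$. Since $Y_{J_0}>2\Theta$, \eqref{eq:step} shows that $Y_J\ge\Theta/2$ for every $J\in\mathcal S$. It also shows that the numbers
\[
Z_J:=Y_J^{-\gamma}\exp\Bigl(-400\gamma^2\sum_{J\subsetneq\tilde J\subset J_0}\tau_{\tilde J}^2\Bigr)
\]
satisfy $\frac12(Z_{J_+}+Z_{J_-})\le Z_J$ whenever $J$ is divided. Hence
\[
\sum_{J\in\mathcal S}|J|Z_J\le|J_0|Z_{J_0}\le|J_0|(2\Theta)^{-\gamma}.
\]
Let $\mathcal S_0=\{J\in\mathcal S:Y_J\le\Theta\}$. For $J\in\mathcal S_0$ we have $Z_J\ge e^{-4}\Theta^{-\gamma}$, and so
\[
\sum_{J\in\mathcal S_0}|J|\le e^42^{-\gamma}|J_0| .
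\]
For such $J$ we also have $X_J\ge\Theta/4>1$, so that $w(I\times J)\le|I||J|$.

It remains to check that the rectangles $I\times J$, $J\in\mathcal S_0$, cover $G\cap R$. Let $(x,y)\in G\cap R$ and $y\in J\in\mathcal S$. The third condition for dividing $J$ holds, since $Q(x,y)\le(10\gamma)^{-2}$. So either $Y_J\le\Theta$ or $J$ is minimal. In the latter case $Y_J\le2\bM'f(x,y)\le2a\le\Theta$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
By \eqref{eq:param} we have $3\Theta=K_n\ell^{5(n-1)}$, where $K_n=180000\,\gamma_n^4K_{n-1}$. We may assume that $3\Theta<m$, since otherwise $\{\bM f>3\Theta\}$ is empty.

By Lemma~\ref{lem:good}, the weight $e^{-4}2^\gamma w\one_G$ is controlled by $f/m$ at level $2\Theta/m$. Theorem~\ref{thm:P} with $\beta=3\Theta/m$ gives
\[
w\bigl(G\cap\{\bM f>3\Theta\}\bigr)\le e^42^{-\gamma}C_nm^{2n-2}\int f .
\]
Since $\gamma\ge\gamma_n(1+\log m)$, we can choose $\gamma_n$, depending only on $n$, so that the right side is at most $\frac12\int f$. Add the estimate of Lemma~\ref{lem:bad}.
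\end{proof}

\section{Box condition implies Carleson condition}\label{sec:box}

\begin{proof}[Proof of Theorem~\ref{thm:dyadic}]
We may assume that $B>0$ and $v(E)<\infty$. Put $m=1/\la$ and $\ell=1+\log(1+m)$, and let
\[
\theta:=K_n\ell^{5(n-1)}\la\ge\la .
\]

\emph{Sets on which $v$ is bounded.} Let $F\subset\{v\le t\}$. Suppose that $R\in T^n$ and $\av{\one_F}{R}>\la$. Applying the hypothesis to subsets of $F\cap R$ whose measure decreases to $\la|R|$, we get $w(R)\le Bt\la|R|$. Thus $w/(Bt\la)$ is controlled by $\one_F/\la$ at level $1$, and Theorem~\ref{thm:T} gives
\begin{equation}\label{eq:layer}
w\{\bM\one_F>\theta\}\le Bt|F| .
\end{equation}

\emph{General sets.} For $k\in\mathbb Z$ put $E_k=E\cap\{2^{k-1}<v\le2^k\}$. These sets partition $E$ up to a null set, and $\sum_k2^k|E_k|\le2v(E)$. Write $E_{\le j}$ and $E_{\ge j}$ for the corresponding unions. Let $L$ be the least integer with $2^L\ge4^n\la^{-2}$. Let $\Omega_j$ be the union of those $R\in T^n$ in which both $E_{\le j}$ and $E_{\ge j+L}$ have density greater than $\theta$. We claim that
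\begin{equation}\label{eq:cover}
\{\bM\one_E>(L+2)\theta\}\subset\bigcup_k\{\bM\one_{E_k}>\theta\}\cup\bigcup_j\Omega_j .
\end{equation}
Indeed, suppose that $\av{\one_E}{R}>(L+2)\theta$ and that every $E_k$ has density at most $\theta$ in $R$. Let $j$ be the least integer for which $E_{\le j}$ has density greater than $\theta$ in $R$. Then $E_{\le j+L-1}$ has density at most $(L+1)\theta$. So $E_{\ge j+L}$ has density greater than $\theta$, and $R\subset\Omega_j$.

By \eqref{eq:layer},
\[
\sum_kw\{\bM\one_{E_k}>\theta\}\le B\sum_k2^k|E_k|\le2Bv(E).
\]
Next, $\Omega_j\subset\{\bM\one_F>\theta\}$ for $F=E_{\le j}\cap\Omega_j$. Using first \eqref{eq:layer} and then \eqref{eq:Doob}, we get
\[
w(\Omega_j)\le B2^j|\Omega_j|\le B2^j4^n\theta^{-2}|E_{\ge j+L}|\le B2^{j+L}|E_{\ge j+L}| .
\]
Therefore $\sum_jw(\Omega_j)\le2B\sum_k2^k|E_k|\le4Bv(E)$.

So the left side of \eqref{eq:cover} has $w$-measure at most $6Bv(E)$. Finally, $(L+2)\theta\lesssim\la\log^{5n-4}(1/\la)$ for $\la\le1/2$.
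\end{proof}

\section{What remains open}

We have not found the best exponent in Theorem~\ref{thm:main}; it lies between $n-1$ and $5n-4$. In particular we do not prove the sharp end-point Fefferman--Stein inequality
\[
w\{Mf>t\}\lesssim\int\frac{|f|}{t}\log^{n-1}\Bigl(e+\frac{|f|}{t}\Bigr)Mw ,
\]
which is known for $A_\infty$ weights, with a constant depending on the weight \cite{Mi,LP}. For arbitrary weights, \eqref{eq:end} gives it with $5n-2$ in place of $n-1$.

Each variable costs one logarithm in \eqref{eq:entropy}, as it does without weights. The other four come from the choice $\gamma\asymp\log m$, which is needed to offset the power of $m$ in the application of Theorem~\ref{thm:P}. A proof of the sharp inequality along these lines would have to avoid that step.

\begin{thebibliography}{AMPVZ}

\bibitem[AMPVZ]{AMPVZ} N. Arcozzi, P. Mozolyako, G. Psaromiligkos, A. Volberg, P. Zorin-Kranich, \emph{Bi-parameter Carleson embeddings with product weights}, arXiv:1906.11150.

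\bibitem[BG]{BG} D. L. Burkholder, R. F. Gundy, \emph{Extrapolation and interpolation of quasi-linear operators on martingales}, Acta Math. 124 (1970).

\bibitem[Car]{Car} L. Carleson, \emph{A counterexample for measures bounded on $H^p$ for the bi-disc}, Mittag-Leffler Report 7 (1974).

\bibitem[Ch]{Ch} S.-Y. A. Chang, \emph{Carleson measure on the bi-disc}, Ann. of Math. 109 (1979).

\bibitem[CWW]{CWW} S.-Y. A. Chang, J. M. Wilson, T. H. Wolff, \emph{Some weighted norm inequalities concerning the Schr\"odinger operators}, Comment. Math. Helv. 60 (1985).

\bibitem[CF]{CF} A. C\'ordoba, R. Fefferman, \emph{A geometric proof of the strong maximal theorem}, Ann. of Math. 102 (1975).

\bibitem[FS]{FS} C. Fefferman, E. M. Stein, \emph{Some maximal inequalities}, Amer. J. Math. 93 (1971).

\bibitem[GG]{GG} M. Giaquinta, E. Giusti, \emph{On the regularity of the minima of variational integrals}, Acta Math. 148 (1982).

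\bibitem[JMZ]{JMZ} B. Jessen, J. Marcinkiewicz, A. Zygmund, \emph{Note on the differentiability of multiple integrals}, Fund. Math. 25 (1935).

\bibitem[Le]{Le} A. K. Lerner, \emph{Failure of the linear $A_2$ bound for the strong maximal operator}, arXiv:2609.14008.

\bibitem[Lin]{Lin} K.-C. Lin, \emph{Harmonic analysis on the bidisc}, Ph.D. thesis, UCLA, 1984.

\bibitem[LL]{LL} L. Liu, T. Luque, \emph{A $B_p$ condition for the strong maximal function}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem[LP]{LP} T. Luque, I. Parissis, \emph{The endpoint Fefferman--Stein inequality for the strong maximal function}, J. Funct. Anal. 266 (2014).

\bibitem[Mi]{Mi} T. Mitsis, \emph{The weighted weak type inequality for the strong maximal function}, J. Fourier Anal. Appl. 12 (2006).

\bibitem[MPVZ]{MPVZ} P. Mozolyako, G. Psaromiligkos, A. Volberg, P. Zorin-Kranich, \emph{Carleson embedding on the tri-tree and on the tri-disc}, Rev. Mat. Iberoam. 38 (2022).

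\bibitem[Mu]{Mu} B. Muckenhoupt, \emph{Weighted norm inequalities for the Hardy maximal function}, Trans. Amer. Math. Soc. 165 (1972).

\bibitem[PP]{PP} M. Paparizos, G. Psaromiligkos, \emph{Weighted Carleson embedding on product of trees in general dimension}, arXiv:2611.29082.

\bibitem[P1]{P1} C. P\'erez, \emph{A remark on weighted inequalities for general maximal operators}, Proc. Amer. Math. Soc. 119 (1993).

\bibitem[P2]{P2} C. P\'erez, \emph{On sufficient conditions for the boundedness of the Hardy--Littlewood maximal operator between weighted $L^p$-spaces with different weights}, Proc. London Math. Soc. 71 (1995).

\bibitem[ST]{ST} H. Saito, H. Tanaka, \emph{The Fefferman--Stein type inequalities for strong and directional maximal operators in the plane}, Canad. Math. Bull. 61 (2018).

\end{thebibliography}

\end{document}
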